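# Shape Holomorphy and the Number of Scattering Resonances of Generic Obstacles in Odd Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Melrose's bound $n(R)\le CR^d$ on the number of scattering resonances in odd dimension $d\ge3$ is attained by generic obstacles of any topology, with Dirichlet or Neumann conditions. In $\mathbb R^3$, along any outward deformation of any smooth obstacle, $n(R)\ge cR^3$ holds for all large $R$, except for a set of parameters of capacity zero. After expressing the scattering determinant through boundary integral operators, we extend it to complex shapes and prove that growth of order $R^d$ propagates along analytic families of obstacles. This yields the generic result in every odd dimension.

## 1. Introduction

Waves scattered by a bounded obstacle $O\subset\mathbb R^d$ oscillate and decay at complex frequencies, called resonances. These replace the eigenvalues of a bounded domain, but far less is known about their number. Let $d\ge3$ be odd, and let $n_O(R)$ count the resonances of modulus less than $R$. Melrose [16] proved that $n_O(R)\le CR^d$. The lower bound available for arbitrary obstacles is $cR^{d-1}$. It goes back to Lax and Phillips [14] and Beale [1], and the gap is discussed in [5]. The order $R^d$ has been reached for particular geometries, such as balls [24, 25] and obstacles with enough trapping [23]. In even dimensions the sharp bound holds for all obstacles [5]. For Schrödinger operators, maximal growth is known for generic potentials [3, 6, 7, 8]. We know of no counterpart for generic obstacles in odd dimensions.

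In this work, we supply that counterpart, with no assumption on the topology of the obstacle or on its trapped rays. Below, *quasi-every* means outside a set of logarithmic capacity zero, and hence of Hausdorff dimension zero. More precisely, we prove the following for both boundary conditions.

1. Let $d\equiv3\pmod 4$, and move the boundary of any obstacle outwards. Then $cR^d\le n(R)\le CR^d$ for all large $R$ and quasi-every value of the parameter (Theorem 5.6).
2. Let $d$ be odd. If one member of a real analytic family of obstacles satisfies $\limsup n(R)/R^d>0$, then quasi-every member does (Theorem 5.7).
3. Let $d$ be odd. Every obstacle is the endpoint of a segment of obstacles on which $\limsup n(R)/R^d>0$ quasi-everywhere, and $n(R)\ge R^d(\log R)^{-\beta}$ for large $R$ almost everywhere. The order of growth equals $d$ on a residual set of obstacles (Corollary 6.3).

We do not prove the lower bound for every obstacle. For $d\equiv1\pmod4$, our bound at all large radii loses a power of $\log R$, unless a volume condition holds.

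Items 2 and 3 rest on the idea of Pinto, Henríquez and Jerez-Hanckes [20], which builds on [13]. One replaces the squared distance between boundary points by a complex bilinear expression, checks that its real part stays positive, and obtains integral operators that depend holomorphically on the shape. Frequency-explicit norm bounds for such operators are given in [12]. Counting resonances requires instead a bound of order $e^{C|\lambda|^d}$ on a Fredholm determinant, for complex shapes and all complex frequencies $\lambda$. We obtain it by low-rank approximation in the style of the fast multipole method [10]. The use of plurisubharmonic functions to spread a lower bound over a family is due to Christiansen [3], for potentials.

Item 1 provides the starting point. It uses the self-adjoint structure and domain monotonicity of the scattering matrix on the imaginary axis, found in [14, 1]. Christiansen [4] used these to bound the scattering determinant from below in even dimensions. In odd dimensions the determinant has factors that may vanish. We control them by a strict form of monotonicity and an averaging argument modelled on Frostman's theorem for inner functions.

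### Outline

Section 2 fixes notation. Section 3 states the scattering problems and their boundary integral formulation. Section 4 constructs the holomorphic extensions, and Section 5 proves the lower bounds. Section 6 applies them to parallel bodies and to random and generic obstacles, and Section 7 concludes. Three technical lemmas are proved in the appendices.

## 2. Preliminaries

Throughout, $d\ge3$ is odd, $\mathbb S$ is the unit sphere, $B_b$ is the closed ball of radius $b$ centred at $0$, and $|\cdot|$ also denotes volume. We set
$$\epsilon_d=(-1)^{(d-1)/2},\qquad a_d=(2\pi)^{1-d}|B_1|.$$
For $v,w\in\mathbb C^d$, the product $v\cdot w$ is bilinear and $|w|$ is the Hermitian norm. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the relevant variables, and $a\cong b$ if also $b\lesssim a$. Singular values are denoted by $\mathfrak s_j$. For trace ideals and determinants we refer to [22].

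### 2.1. Obstacles and parametrizations

An *obstacle* is the closure $O$ of a nonempty bounded open set with $C^\infty$ boundary, such that $\mathbb R^d\setminus O$ is connected. Let $\Gamma=\partial O$, with outward normal $\nu$.

Let $\mathfrak R$ be the set of smooth embeddings $\mathbf r:\Gamma\to\mathbb R^d$ isotopic to the inclusion. It is open in $C^\infty(\Gamma;\mathbb R^d)$, and each $\mathbf r(\Gamma)$ bounds an obstacle $O_{\mathbf r}$. For $\mathbf r\in C^2(\Gamma;\mathbb C^d)$, define $\mathbf n_{\mathbf r}(y)\in\mathbb C^d$ by
$$\mathbf n_{\mathbf r}(y)\cdot v=\det\big(v,D\mathbf r(y)e_1,\dots,D\mathbf r(y)e_{d-1}\big),$$
where $(\nu(y),e_1,\dots,e_{d-1})$ is a positive orthonormal frame. This vector is polynomial in $D\mathbf r$. For $\mathbf r\in\mathfrak R$, the form $\mathbf n_{\mathbf r}\,dS$ is the pull-back of $\nu\,dS$ from $\partial O_{\mathbf r}$.

### 2.2. Polar sets

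A Borel set is *polar* if it has logarithmic capacity zero. Countable unions of polar sets are polar. We use the following standard facts [21, Chapter 3].

**(P1)** A non-polar Borel set carries a probability measure $m$ with $\sup_\zeta\int\log^+|t-\zeta|^{-1}\,dm(t)<\infty$.

**(P2)** Let $v_k\le0$ be subharmonic on a domain $U\subset\mathbb C$, with $\inf_k v_k(z_0)>-\infty$ for some $z_0\in U$. Then $\limsup_k v_k>-\infty$ quasi-everywhere.

**(P3)** Under the hypotheses of (P2), for each compact interval $\mathcal I\subset U$ there is $M>0$ with $\sup_k\int_{\mathcal I}e^{-v_k/M}<\infty$.

Here (P1) is Frostman's theorem and (P2) follows from the Brelot–Cartan theorem. For (P3), the $v_k$ are bounded in $L^1_{\rm loc}$. Near $\mathcal I$ they are therefore logarithmic potentials of measures of bounded mass, up to uniformly bounded terms, and Jensen's inequality applies.

## 3. Scattering Problems and Boundary Integral Formulation

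### 3.1. Exterior Boundary Value Problems

For $f\in L^2(\mathbb S)$ and $\operatorname{Im}\lambda>0$, let $u_f(x)=\int_{\mathbb S}e^{i\lambda\omega\cdot x}f(\omega)\,d\omega$.

**Problem 3.1 (Dirichlet and Neumann scattering).** Find $v_f\in H^1(\mathbb R^d\setminus O)$ with $(\Delta+\lambda^2)v_f=0$ such that, on $\Gamma$,
$$u_f+v_f=0\quad\text{(Dirichlet)}\qquad\text{or}\qquad\partial_\nu(u_f+v_f)=0\quad\text{(Neumann)}.$$

We fix one of the two conditions. The scattering matrix is given by the far field of $v_f$:
$$(S(\lambda)f-f)(\omega)=c(\lambda)\int_\Gamma\big(v_f\,\partial_\nu e^{-i\lambda\omega\cdot y}-e^{-i\lambda\omega\cdot y}\,\partial_\nu v_f\big)\,dS_y,\qquad c(\lambda)=\frac{i\lambda^{d-2}}{2(2\pi)^{d-1}}.\tag{3.1}$$
The operator $S(\lambda)-I$ is of trace class, and we put $s(\lambda)=\det S(\lambda)$. Resonances are the poles of the meromorphically continued exterior resolvent, counted with multiplicity. We rely on the following known results.

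**Theorem 3.2.** *For either boundary condition:*

1. *The function $s$ extends meromorphically to $\mathbb C$ and is holomorphic for $\operatorname{Im}\lambda\ge0$. It satisfies $s(0)=1$ and $s(\lambda)\overline{s(\bar\lambda)}=s(\lambda)s(-\lambda)=1$. Its poles are the resonances, with multiplicity.*
2. *$\log|s(\lambda)|\lesssim(1+|\lambda|)^d$ for $\operatorname{Im}\lambda\ge0$.*
3. *For real $x$, $s(x)=e^{-i\Theta(x)}$, where $\Theta$ is smooth and odd and $\Theta(x)=a_d|O|x^d+o(x^d)$ as $x\to\infty$.*

See [9, Chapter 4] for item 1, [19] for item 2, and [17, 2] for item 3. All three are collected in [24, Sections 2–3], where the phase is $-\Theta/2\pi$.

### 3.2. Boundary Integral Formulation

Let $G_\lambda$ be the outgoing fundamental solution of $-\Delta-\lambda^2$. As $d$ is odd, there is a polynomial $P$ such that, with $\rho=\sqrt{w\cdot w}$,
$$\nabla G_\lambda(w)=\rho^{-d}P(\lambda\rho)e^{i\lambda\rho}\,w,\qquad G_\lambda(w)-G_{-\lambda}(w)=c(\lambda)\int_{\mathbb S}e^{i\lambda\omega\cdot w}\,d\omega;\tag{3.2}$$
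see [9, Section 3.1]. Let $\mathsf K=\mathsf K_{\mathbf r}(\lambda)$ be the operator on $L^2(\Gamma)$ with kernel
$$k(x,y)=\mp2\,\nabla G_\lambda\big(\mathbf r(x)-\mathbf r(y)\big)\cdot\mathbf n_{\mathbf r}(y),\tag{3.3}$$
where the upper sign is for the Dirichlet condition. Put $\mathsf F=\mathsf K_{\mathbf r}(-\lambda)-\mathsf K_{\mathbf r}(\lambda)$. By (3.2), $\mathsf F$ is a product of two Hilbert–Schmidt operators, passing through $L^2(\mathbb S)$.

**Lemma 3.3.** *Let $\mathbf r\in\mathfrak R$ and $\operatorname{Im}\lambda>0$, and let $I+\mathsf K$ be invertible. Then the scattering determinant of $O_{\mathbf r}$ is*
$$s_{\mathbf r}(\lambda)=\det\big(I+(I+\mathsf K)^{-1}\mathsf F\big).$$

*Proof.* By pull-back we may work on $\partial O_{\mathbf r}$. We use the jump relations for layer potentials [15].

In the Dirichlet case, $v_f$ is the double layer potential with density $\psi=-2(I+\mathsf K)^{-1}\mathsf Ef$, where $\mathsf Ef$ is the trace of $u_f$. The integral in (3.1) equals
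$$(\mathsf N\psi)(\omega):=\int\psi\,\partial_\nu e^{-i\lambda\omega\cdot y}\,dS_y .$$
Thus $S=I-2c(\lambda)\mathsf N(I+\mathsf K)^{-1}\mathsf E$. By (3.2), $-2c(\lambda)\mathsf{EN}=\mathsf F$, and $\det(I+XY)=\det(I+YX)$ gives the claim.

In the Neumann case, $v_f$ is the single layer potential with density $2(I+\mathsf K^\top)^{-1}\partial_\nu u_f$. The same computation gives $\det(I+(I+\mathsf K^\top)^{-1}\mathsf F^\top)$, which is the same number. ∎

## 4. Holomorphic Extensions

Let $\mathfrak K\subset\mathfrak R$ be compact in the $C^2$ norm. Following [20], let $\mathfrak K_\delta$ be its open $\delta$-neighbourhood in $C^2(\Gamma;\mathbb C^d)$. Constants in this section depend only on $\Gamma$ and $\mathfrak K$.

### 4.1. Holomorphic Extension of the Integral Kernel

On the cone $\mathcal C=\{w\in\mathbb C^d:|\operatorname{Im}w|<\frac12|\operatorname{Re}w|\}$ we have $\operatorname{Re}(w\cdot w)\ge\frac35|w|^2$. The principal root $\rho=\sqrt{w\cdot w}$ is therefore holomorphic there, with $\operatorname{Re}\rho\cong|\rho|\cong|w|$. Hence $G_\lambda$ extends to a holomorphic solution of the Helmholtz equation on $\mathcal C$. The identities (3.2) persist, and
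$$|\nabla G_\lambda(w)|\lesssim|w|^{1-d}e^{C|\lambda||w|},\qquad w\in\mathcal C,\ \lambda\in\mathbb C.\tag{4.1}$$

**Lemma 4.1.** *There is $\delta>0$ such that, for $\mathbf r\in\mathfrak K_\delta$ and distinct $x,y\in\Gamma$, the vector $w=\mathbf r(x)-\mathbf r(y)$ satisfies*
$$|\operatorname{Im}w|\le\tfrac14|\operatorname{Re}w|,\qquad|w|\cong|x-y|,\qquad|w\cdot\mathbf n_{\mathbf r}(y)|\lesssim|x-y|^2 .$$

*Proof.* By compactness, the elements of $\mathfrak K$ are uniformly bi-Lipschitz. The map $\mathbf r$ differs from one of them by a map with Lipschitz constant $\lesssim\delta$, which gives the first two claims. The third follows from Taylor's formula, since $\mathbf n_{\mathbf r}(y)$ annihilates the range of $D\mathbf r(y)$. ∎

Fix this $\delta$. Formula (3.3) now makes sense on $\mathfrak K_\delta\times\mathbb C$, and
$$|k(x,y)|\lesssim|x-y|^{2-d}e^{C|\lambda||x-y|}.\tag{4.2}$$
For $\lambda=i\sigma$ with $\sigma>0$, the exponential may be replaced by $e^{-c\sigma|x-y|}$. By Schur's test, we can therefore fix $\lambda_0=i\sigma_0$, with $\sigma_0\ge1$, such that $\|\mathsf K_{\mathbf r}(\lambda_0)\|\le\frac12$ on $\mathfrak K_\delta$.

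**Lemma 4.2.** *For $\mathbf r\in\mathfrak K_\delta$, $R\ge1$ and $|\lambda|\le R$,*
$$\sum_j\log\big(1+\mathfrak s_j(\mathsf K_{\mathbf r}(\lambda))^d\big)\lesssim R^d .$$

*Proof.* See Appendix A. ∎

### 4.2. Holomorphic Extension of the Scattering Determinant

**Theorem 4.3.** *There are holomorphic functions $D,\widetilde D$ on $\mathfrak K_\delta\times\mathbb C$ such that*
$$\log|D(\mathbf r,\lambda)|\lesssim(1+|\lambda|)^d,\qquad|D(\mathbf r,\lambda_0)|\gtrsim1,$$
*and $s_{\mathbf r}=\widetilde D(\mathbf r,\cdot)/D(\mathbf r,\cdot)$ for $\mathbf r\in\mathfrak R\cap\mathfrak K_\delta$.*

*Proof.* For $x\neq y$, the kernel (3.3) is holomorphic in $(\mathbf r,\lambda)$. By (4.2), $\mathsf K$ is locally bounded and weakly holomorphic, and so it is holomorphic in operator norm. By Lemma 4.2, $\mathsf K^d$ is locally bounded in trace norm. So is $\mathsf F$, by its factorization. Put $\mathsf P=\sum_{k=0}^{d-1}(-\mathsf K)^k$ and
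$$D=\det(I+\mathsf K^d),\qquad\widetilde D=\det(I+\mathsf K^d+\mathsf{PF}).$$
These are locally bounded limits of determinants of finite-dimensional compressions, hence holomorphic.

Weyl's inequality gives $|D|\le\prod_j(1+\mathfrak s_j(\mathsf K)^d)$. At $\lambda_0$, where $\|\mathsf K\|\le\frac12$, it also gives $|D|\ge\exp(-2\sum_j\mathfrak s_j(\mathsf K)^d)$. Both bounds now follow from Lemma 4.2.

Finally, $I+\mathsf K^d=\mathsf P(I+\mathsf K)$ because $d$ is odd. Lemma 3.3 then gives $Ds_{\mathbf r}=\widetilde D$ near $\lambda_0$, and hence everywhere. ∎

**Corollary 4.4.** *For each $R$, the map $\mathfrak R\ni\mathbf r\mapsto n_{O_{\mathbf r}}(R)$ is lower semicontinuous.*

*Proof.* By Theorem 4.3, $s_{\mathbf r'}\to s_{\mathbf r}$ as $\mathbf r'\to\mathbf r$, uniformly on circles that avoid the zeros of $D(\mathbf r,\cdot)$. The resonances are the conjugates of the zeros of $s$ in the upper half-plane, where $s$ is holomorphic. Rouché's theorem concludes. ∎

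## 5. Lower Bounds on the Number of Resonances

The argument has three steps.

1. We bound $|s|$ from below on the imaginary axis, for quasi-every member of an expanding family.
2. We convert this bound into a count of resonances.
3. We use Theorem 4.3 to carry the count along arbitrary analytic families.

### 5.1. The Imaginary Axis

Let $\lambda=i\sigma$ with $\sigma\ge1$, and let $f$ be real, so that $u_f$ and $v_f$ are real. Set
$$q_O(f)=\int_O\big(|\nabla u_f|^2+\sigma^2u_f^2\big)+\int_{\mathbb R^d\setminus O}\big(|\nabla v_f|^2+\sigma^2v_f^2\big).$$
By Green's formula, $\int_\Gamma(v_f\partial_\nu u_g-u_g\partial_\nu v_f)=\mp q_O(f,g)$, with the upper sign for the Dirichlet condition. Since $c(i\sigma)$ is real, (3.1) gives
$$S(i\sigma)=I+\mathcal JT_O,\qquad\langle T_Of,f\rangle=|c(i\sigma)|\,q_O(f).$$
Here $\mathcal Jf(\omega)=\pm f(-\omega)$, with a sign that depends only on $d$ and the boundary condition.

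Let $\mu_j^\pm(O,\sigma)$ be the positive eigenvalues of $\pm T_O^{1/2}\mathcal JT_O^{1/2}$, in decreasing order and completed by zeros. Then
$$|s(i\sigma)|=\prod_j(1+\mu_j^+)\,|1-\mu_j^-|.\tag{5.1}$$
The $\mu_j^\pm$ are continuous in $\sigma$. They are invariant under translations of $O$, which conjugate $S$ by a multiplication operator.

**Lemma 5.1.** *If $O+B_\eta\subset O'$ with $0\le\eta\le\frac12$, then $\mu_j^\pm(O,\sigma)\le e^{-\eta^2/2}\mu_j^\pm(O',\sigma)$.*

*Proof.* In the Dirichlet case, $q_O(f)$ is the minimum of
$$\mathcal E(w)=\int_{\mathbb R^d}|\nabla w|^2+\sigma^2w^2$$
over $w\in H^1(\mathbb R^d)$ with $w=u_f$ on $O$. The minimizer equals $-v_f$ outside $O$. In the Neumann case, it is the minimum of
$$\mathcal E(w)=\int_{\mathbb R^d}|w|^2+\sigma^{-2}(\operatorname{div}w)^2$$
over $w\in H(\operatorname{div};\mathbb R^d)$ with $w=\nabla u_f$ on $O$. The minimizer equals $-\nabla v_f$ outside $O$.

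Let $w$ be the minimizer for $O'$, and take the Agmon-type weight
$$\chi=\exp\big(-\eta\sigma\min\{\operatorname{dist}(\cdot,O),\eta\}\big).$$
Then $\chi w$ is admissible for $O$, and $|\nabla\chi|\le\eta\sigma\chi$. In both cases, expanding the squares gives
$$\mathcal E(\chi w)\le\mathcal E(w,\chi^2w)+\eta^2\mathcal E(\chi w).$$
The function $(\chi^2-e^{-2\eta^2\sigma})w$ is Lipschitz and vanishes outside $O'$. On $O'$, $w$ coincides with an entire solution of the Euler–Lagrange equation. Hence $\mathcal E(w,\chi^2w)=e^{-2\eta^2\sigma}\mathcal E(w)$. As $\sigma\ge1$ and $1-\eta^2\ge e^{-3\eta^2/2}$, we obtain $T_O\le e^{-\eta^2/2}T_{O'}$.

It follows that $T_O^{1/2}=e^{-\eta^2/4}\,\mathsf C\,T_{O'}^{1/2}$ for a contraction $\mathsf C$. Therefore
$$T_O^{1/2}\mathcal JT_O^{1/2}=e^{-\eta^2/2}\,\mathsf C\,\big(T_{O'}^{1/2}\mathcal JT_{O'}^{1/2}\big)\,\mathsf C^*,$$
and the min-max principle gives the claim. ∎

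**Lemma 5.2.** *For each ball $B$ there is $C$ such that, for $\sigma\ge1$,*
$$\sum_{j>C\sigma^{d-1}}\mu_j^\pm(B,\sigma)\le\tfrac12,\qquad\sum_{\pm,\,j}\log^+\mu_j^\pm(B,\sigma)\ge2^{d/2}a_d|B|\,\sigma^d-C\sigma^{d-1}.$$

*Proof.* See Appendix B.1. ∎

### 5.2. Expanding Families

**Definition 5.3.** A family of obstacles $\{O_t\}_{t\in\mathcal I}$, with $\mathcal I$ a compact interval, is *expanding* if there is $c>0$ such that $O_t+B_{c(t'-t)}\subset O_{t'}$ whenever $t<t'$.

Every smooth family with strictly positive outward normal velocity is expanding. Indeed, its signed distance function decreases at a definite rate near the boundary.

**Lemma 5.4.** *Let $\{O_t\}$ be expanding. For quasi-every $t$ and every ball $B\subset O_t$, there is a function $\Lambda\ge0$ such that*
$$\log|s_t(i\sigma)|\ge2^{d/2}a_d|B|\,\sigma^d-\Lambda(\sigma)\quad(\sigma\ge1),\qquad\int_1^\infty\frac{\Lambda(\sigma)}{\sigma^{d+1}}\,d\sigma<\infty .$$

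*Proof.* Put $\ell(\mu)=-\log(1-\min\{\mu,\mu^{-1}\})\in[0,\infty]$, so that $\log|1-\mu|=\log^+\mu-\ell(\mu)$. Let
$$L(t,\sigma)=\sum_j\ell\big(\mu_j^-(O_t,\sigma)\big).$$
By (5.1) and Lemmas 5.1 and 5.2, the inequality holds with $\Lambda=L(t,\cdot)+C\sigma^{d-1}$. It remains to show that
$$E=\Big\{t:\int_1^\infty L(t,\sigma)\,\sigma^{-d-1}d\sigma=\infty\Big\}$$
is polar. This set is Borel, because $\mu_j^-$ is monotone in $t$ and continuous in $\sigma$.

Fix $\sigma$. All $O_t$ lie in one ball. By Lemmas 5.1 and 5.2, the indices $j>C\sigma^{d-1}$ therefore contribute at most $1$ to $L$.

Now fix one of the remaining indices, and write $\mu(t)=\mu_j^-(O_t,\sigma)$. By Lemma 5.1, there is $c_1>0$, independent of $j$ and $\sigma$, such that
$$\mu(t)\le e^{-c_1(t'-t)^2}\mu(t')\qquad\text{for }t<t'.$$
Choose $t_j\in\mathcal I$ with $\mu\le1$ to the left of $t_j$ and $\mu>1$ to its right. Comparing $t$ with points that tend to $t_j$ from the same side gives $|\log\mu(t)|\ge c_1(t-t_j)^2$. Consequently,
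$$L(t,\sigma)\le1+\sum_{j\le C\sigma^{d-1}}\Big(C+2\log^+\frac1{|t-t_j|}\Big).$$

Suppose that $E$ is not polar, and let $m$ be a measure on $E$ as in (P1). Then $\int L(t,\sigma)\,dm(t)\lesssim\sigma^{d-1}$. By Tonelli's theorem, $\int_1^\infty L\,\sigma^{-d-1}d\sigma$ is finite $m$-almost everywhere. This contradicts the definition of $E$. ∎

Let $n_O^\Sigma(R)$ count the resonances of modulus less than $R$ in
$$\Sigma=\{-i\varrho e^{i\vartheta}:\ \varrho>0,\ |\vartheta|<\pi/2,\ \sin(d|\vartheta|)>0\}.$$
For $d=3$, this is the sector $0<|\vartheta|<\pi/3$ around the negative imaginary axis.

**Lemma 5.5.** *Suppose that $\log|s(i\sigma)|\ge\gamma\sigma^d-\Lambda(\sigma)$ for $\sigma\ge1$, with $\gamma\ge0$ and $\Lambda$ as in Lemma 5.4. If $\kappa=(\gamma-\epsilon_da_d|O|)/\pi$ is positive, then*
$$\liminf_{R\to\infty}R^{-d}n_O^\Sigma(R)>0,\qquad\limsup_{R\to\infty}R^{-d}n_O^\Sigma(R)\ge\kappa .$$

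*Proof.* See Appendix B.2. ∎

Lemmas 5.4 and 5.5 together give our first main result.

**Theorem 5.6.** *Let $\{O_t\}_{t\in\mathcal I}$ be an expanding family. The following holds for quasi-every $t\in\mathcal I$. If $B\subset O_t$ is a ball and*
$$\kappa=\frac{a_d}{\pi}\big(2^{d/2}|B|-\epsilon_d|O_t|\big)>0,\tag{5.2}$$
*then there is $c_t>0$ such that*
$$n_{O_t}(R)\ge n^\Sigma_{O_t}(R)\ge c_tR^d\quad\text{for all large }R,\qquad\limsup_{R\to\infty}R^{-d}n^\Sigma_{O_t}(R)\ge\kappa .$$
*Condition (5.2) always holds when $d\equiv3\pmod4$.*

### 5.3. Analytic Families

The next result requires no monotonicity. It is the step that uses complex shapes.

**Theorem 5.7.** *Let $\mathcal I$ be a compact interval, and let $\mathcal I\ni z\mapsto\mathbf r_z\in\mathfrak R$ be real analytic as a map into $C^2(\Gamma;\mathbb R^d)$. Write $n_z=n_{O_{\mathbf r_z}}$, and let $z_0\in\mathcal I$.*

1. *If $\limsup R^{-d}n_{z_0}(R)>0$, then for quasi-every $z\in\mathcal I$,*
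$$\limsup_{R\to\infty}R^{-d}n_z(R)>0.\tag{5.3}$$
2. *If $\liminf R^{-d}n_{z_0}(R)>0$, then there is $\beta>0$ such that, for almost every $z\in\mathcal I$,*
$$n_z(R)\ge R^d(\log R)^{-\beta}\quad\text{for all large }R.\tag{5.4}$$

*Proof.* Take $\mathfrak K=\{\mathbf r_z:z\in\mathcal I\}$. The family extends to a holomorphic map $U\to\mathfrak K_\delta$ on an open rectangle $U\supset\mathcal I$. We regard $D$ and $\widetilde D$ as functions on $U\times\mathbb C$.

*Removing spurious zeros.* The function $D$ may have zeros that are not resonances. Since $U\times\mathbb C$ is convex, we can write $\widetilde D/D=D_1/D_0$, with $D_0,D_1$ holomorphic and coprime at every point [11, Chapter VIII]. Then $D/D_0$ is holomorphic, so $D_0(z,\lambda_0)\ne0$.

The set $\{D_0=D_1=0\}$ is discrete, so its projection $Z\subset U$ is countable. For $z\in\mathcal I$ we have $s_{\mathbf r_z}=D_1(z,\cdot)/D_0(z,\cdot)$. Hence the zeros of $D_0(z,\cdot)$ include the resonances, with multiplicity, and coincide with them when $z\notin Z$.

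*A plurisubharmonic counting function.* By Jensen's formula,
$$N(z,R):=\sum_{D_0(z,\zeta)=0}\log^+\frac R{|\zeta-\lambda_0|}=\frac1{2\pi}\int_0^{2\pi}\log\frac{|D_0(z,\lambda_0+Re^{i\theta})|}{|D_0(z,\lambda_0)|}\,d\theta .$$
Thus $(z,\lambda)\mapsto N(z,|\lambda|)$ is plurisubharmonic on $U\times\mathbb C$, and $N$ is continuous and nondecreasing in $R$. The zeros of $D_0$ are among those of $D$. Theorem 4.3 and Jensen's formula for $D$ therefore give
$$N(z,R)\le C_1R^d\qquad(z\in U,\ R\ge1).\tag{5.5}$$
We also have
$$n_z(R)\le N\big(z,e(R+\sigma_0)\big)\quad(z\in\mathcal I),\qquad N(z,R)\le\int_{\sigma_0}^Rn_z(\tau+\sigma_0)\,\frac{d\tau}\tau\quad(z\in\mathcal I\setminus Z).\tag{5.6}$$

For $m>C_1$, let $\varrho_m(z)=\sup\{R:N(z,R)<m\}$. The Hartogs domain $\{|\lambda|<\varrho_m(z)\}$ is a sublevel set of a plurisubharmonic function on $U\times\mathbb C$, and so it is pseudoconvex. By Hartogs' theorem, $-\log\varrho_m$ is subharmonic or identically $-\infty$. By (5.5),
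$$v_m(z):=\frac1d\log\frac m{C_1}-\log\varrho_m(z)\le0\qquad\text{on }U .$$

*Proof of item 1.* By (5.6), there are $R_k\to\infty$ with $m_k:=N(z_0,R_k)\gtrsim R_k^d$. Then $\varrho_{m_k}(z_0)\le R_k$, so $v_{m_k}(z_0)$ is bounded below. By (P2), $\limsup_kv_{m_k}(z)>-\infty$ for quasi-every $z$.

For such $z$, we have $\varrho_{m_k}(z)\le C_zm_k^{1/d}$ along a subsequence, while $N(z,\varrho_{m_k}(z))=m_k$. Hence $\limsup R^{-d}N(z,R)>0$. If also $z\in\mathcal I\setminus Z$, then (5.6) gives (5.3).

*Proof of item 2.* Now $v_m(z_0)$ is bounded below for all large $m$. By (P3), the set $\{z\in\mathcal I:v_{2^k}(z)<-2M\log k\}$ has measure $\lesssim k^{-2}$. By the Borel–Cantelli lemma, almost every $z$ satisfies
$$\varrho_{2^k}(z)\lesssim2^{k/d}k^{2M}\qquad\text{for all large }k.$$
It follows that $N(z,R)\gtrsim R^d(\log R)^{-2Md}$ for large $R$. By (5.6), $N(z,R)\le n_z(R+\sigma_0)\log R$ for $z\notin Z$. This proves (5.4) with $\beta=2Md+2$. ∎

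## 6. Applications: Parallel Bodies, Random and Generic Obstacles

### 6.1. Parallel Bodies

For small $t\ge0$, the sets $O+B_t$ are obstacles and form an expanding family. Since $a_3=1/(3\pi)$, Theorem 5.6 and Melrose's upper bound give the following.

**Corollary 6.1.** *Let $O\subset\mathbb R^3$ be any obstacle. For quasi-every small $t>0$, the obstacle $O_t=O+B_t$ satisfies $n_{O_t}(R)\cong R^3$ for large $R$, and*
$$\limsup_{R\to\infty}R^{-3}n^\Sigma_{O_t}(R)>\frac{|O_t|}{3\pi^2}.$$

For example, this covers any finite union of disjoint balls with prescribed centres, for quasi-every common radius.

### 6.2. Affine-Parametric Obstacles

Consider the model of shape uncertainty used in [20],
$$\mathbf r_{\mathbf y}=\mathbf r^0+\sum_{n\ge1}y_n\mathbf r^n,\qquad\mathbf y\in[-1,1]^{\mathbb N}.$$
Assume that $\sum_n\|\mathbf r^n\|_{C^k}<\infty$ for every $k$, and that $\mathbf r_{\mathbf y}\in\mathfrak R$ for every $\mathbf y$.

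**Corollary 6.2.** *Let $d\equiv3\pmod4$, and suppose that $\mathbf r^1\cdot\mathbf n_{\mathbf r_{\mathbf y}}>0$ on $\Gamma$ for every $\mathbf y$. If the $y_n$ are independent and uniformly distributed, then almost surely $n_{O_{\mathbf r_{\mathbf y}}}(R)\cong R^d$ for large $R$.*

*Proof.* The event is Borel by Corollary 4.4. For fixed $y_2,y_3,\dots$, the family is expanding in $y_1$. Apply Theorem 5.6 and Fubini's theorem. ∎

### 6.3. Generic Obstacles in Every Odd Dimension

**Corollary 6.3.** *Let $d\ge3$ be odd, and let $O$ be any obstacle. There is $\mathbf e\in C^\infty(\Gamma;\mathbb R^d)$ such that $\mathbf r_z=\mathrm{id}+z\mathbf e$ lies in $\mathfrak R$ for all $z\in[0,1]$, satisfies (5.3) for quasi-every $z$, and satisfies (5.4) for almost every $z$. Moreover, the set*
$$\Big\{\mathbf r\in\mathfrak R:\ \limsup_{R\to\infty}\frac{\log n_{O_{\mathbf r}}(R)}{\log R}=d\Big\}$$
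*is residual in $\mathfrak R$ for the $C^\infty$ topology.*

*Proof.* Choose the origin so that $B_b\subset O\subset B_{b'}$ with $b<b'$. Let $\phi$ be a smooth increasing bijection of $[0,\infty)$, linear near $0$, with $\phi'>0$, $\phi(b)=1$ and $\phi(b')=\frac65$. Put $\Phi(x)=\phi(|x|)x/|x|$. Each map $(1-z)\,\mathrm{id}+z\Phi$, $z\in[0,1]$, is a diffeomorphism of $\mathbb R^d$, and $B_1\subset\Phi(O)\subset B_{6/5}$.

Let $\tilde\nu$ be the outward normal of $\Phi(O)$, and set $\mathbf e_t=\Phi+t\,\tilde\nu\circ\Phi-\mathrm{id}$ on $\Gamma$. For small $t\ge0$, the whole segment $\mathrm{id}+z\mathbf e_t$, $z\in[0,1]$, lies in $\mathfrak R$, because $\mathfrak R$ is open. Its endpoint at $z=1$ bounds $\Phi(O)+B_t$.

These obstacles form an expanding family. They satisfy (5.2) with $B=B_1$ as long as $\frac65+t<\sqrt2$. Theorem 5.6 therefore provides a small $t$ for which $\liminf R^{-d}n(R)>0$ at the endpoint. Take $\mathbf e=\mathbf e_t$ and apply Theorem 5.7 with $z_0=1$.

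Since $O$ was arbitrary, the parametrizations satisfying (5.3) are dense in $\mathfrak R$. Hence the sets
$$\{\mathbf r:\ n_{O_{\mathbf r}}(R)>R^{d-1/k}\text{ for some }R>k\},\qquad k\ge1,$$
are dense. They are open by Corollary 4.4. On their intersection the order of growth is at least $d$, and by [16] it equals $d$. ∎

## 7. Conclusions and Future Work

Melrose's bound has the correct order for generic obstacles, in every odd dimension and every isotopy class. Two questions remain open here. The first is whether the polar exceptional sets are empty. Our argument does not exclude that, for a particular obstacle, some $\mu_j^-$ stays extremely close to $1$ over long ranges of $\sigma$. The second is whether condition (5.2) can be dropped when $d\equiv1\pmod4$.

## References

1. J. T. Beale, *Purely imaginary scattering frequencies for exterior domains*, Duke Math. J. 41 (1974).
2. T. Christiansen, *Spectral asymptotics for compactly supported perturbations of the Laplacian on $\mathbb R^n$*, Comm. Partial Differential Equations 23 (1998).
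3. T. Christiansen, *Several complex variables and the distribution of resonances in potential scattering*, Comm. Math. Phys. 259 (2005).
4. T. Christiansen, *Lower bounds for resonance counting functions for obstacle scattering in even dimensions*, arXiv:1409.7608.
5. T. Christiansen, *A sharp lower bound for a resonance-counting function in even dimensions*, arXiv:1510.04952.
6. T. Christiansen and P. D. Hislop, *The resonance counting function for Schrödinger operators with generic potentials*, Math. Res. Lett. 12 (2005).
7. T. Cunningham, *Schrödinger operators with generic potentials achieve maximal resonance density*, arXiv:2606.09358.
8. T.-C. Dinh and D.-V. Vu, *Asymptotic number of scattering resonances for generic Schrödinger operators*, arXiv:1207.4273.
9. S. Dyatlov and M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.
10. L. Greengard and V. Rokhlin, *A fast algorithm for particle simulations*, J. Comput. Phys. 73 (1987).
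11. R. Gunning and H. Rossi, *Analytic Functions of Several Complex Variables*, Prentice-Hall, 1965.
12. F. Henríquez, J. Dölz and J. Pinto, *Shape holomorphy of the Calderón projector on Lipschitz surfaces: frequency-explicit bounds for the Helmholtz operator*, arXiv:2611.12659.
13. F. Henríquez and C. Schwab, *Shape holomorphy of the Calderón projector for the Laplacian in $\mathbb R^2$*, Integral Equations Operator Theory 93 (2021).
14. P. D. Lax and R. S. Phillips, *Decaying modes for the wave equation in the exterior of an obstacle*, Comm. Pure Appl. Math. 22 (1969).
15. W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge University Press, 2000.
16. R. B. Melrose, *Polynomial bound on the distribution of poles in scattering by an obstacle*, Journées Équations aux Dérivées Partielles (1984).
17. R. B. Melrose, *Weyl asymptotics for the phase in obstacle scattering*, Comm. Partial Differential Equations 13 (1988).
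18. F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
19. V. Petkov and M. Zworski, *Semi-classical estimates on the scattering determinant*, Ann. Henri Poincaré 2 (2001).
20. J. Pinto, F. Henríquez and C. Jerez-Hanckes, *Shape holomorphy of boundary integral operators on multiple open arcs*, arXiv preprint, 2023.
21. T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.
22. B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.
23. P. Stefanov, *Quasimodes and resonances: sharp lower bounds*, Duke Math. J. 99 (1999).
24. P. Stefanov, *Sharp upper bounds on the number of the scattering poles*, J. Funct. Anal. 231 (2006).
25. M. Zworski, *Sharp polynomial bounds on the number of scattering poles of radial potentials*, J. Funct. Anal. 82 (1989).

## Appendix A. Proof of Lemma 4.2

*Dyadic decomposition.* For $p\ge0$, let $\mathcal Q_p$ consist of the nonempty intersections of $\Gamma$ with the half-open dyadic cubes of side $2^{-p}$. Then $\#\mathcal Q_p\lesssim2^{p(d-1)}$. Choose a point $x_Q$ in each $Q$, and fix a large constant $A>\max\{\operatorname{diam}\Gamma,2\sqrt d\}$.

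For $x\in Q\in\mathcal Q_p$, let $\chi_p(x,y)$ be the indicator of $\{|y-x_Q|\ge A2^{-p}\}$. Then $\chi_0=0$. For each $n\ge0$ we can write
$$\mathsf K=\sum_{p=1}^n\mathsf K_p+\mathsf R_n,$$
where $\mathsf K_p$ has kernel $(\chi_p-\chi_{p-1})k$ and $\mathsf R_n$ has kernel $(1-\chi_n)k$. By (4.2) and Schur's test,
$$\|\mathsf R_n\|\lesssim2^{-n}e^{CR2^{-n}}.$$

*Low-rank approximation.* For $x\in Q\in\mathcal Q_p$, the factor $\chi_p-\chi_{p-1}$ depends only on $y$. It is supported where $A2^{-p}\le|y-x_Q|\le3A2^{-p}$. For such $y$, put $w_0=\mathbf r(x_Q)-\mathbf r(y)$ and
$$g_y(\xi)=\mp2\,\nabla G_\lambda(w_0+\xi)\cdot\mathbf n_{\mathbf r}(y),\qquad\text{so that}\qquad k(x,y)=g_y\big(\mathbf r(x)-\mathbf r(x_Q)\big).$$
By Lemma 4.1, $w_0+\xi\in\mathcal C$ for $|\xi|\le|w_0|/8$. On this ball, $g_y$ is a holomorphic solution of $(\Delta+\lambda^2)g=0$. By (4.1), it satisfies $|g_y|\lesssim2^{p(d-1)}e^{CR2^{-p}}$ there.

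If $A$ is large, then $|\mathbf r(x)-\mathbf r(x_Q)|\le|w_0|/24$. By Cauchy's estimates, replacing $g_y$ by its Taylor polynomial of degree $m$ changes $k(x,y)$ by at most a constant times $2^{p(d-1)}e^{CR2^{-p}-m}$.

The Helmholtz equation determines this polynomial linearly from its coefficients of order at most one in $\xi_1$. The polynomial therefore lies in a space of dimension $\lesssim(m+1)^{d-1}$ that does not depend on $y$. Using Schur's test again, we obtain an operator $\mathsf K_{p,m}$ with
$$\operatorname{rank}\mathsf K_{p,m}\lesssim2^{p(d-1)}(m+1)^{d-1},\qquad\|\mathsf K_p-\mathsf K_{p,m}\|\lesssim e^{CR2^{-p}-m}.$$

*Summation.* For $1\le p\le n$, take $m=\lceil CR2^{-p}\rceil+2n$. The errors add up to at most a constant times $ne^{-2n}\le2^{-n}$. The ranks add up to at most
$$M_n=C'n^d\max\{R,2^n\}^{d-1}.$$
Hence $\mathfrak s_j(\mathsf K)\lesssim2^{-n}e^{CR2^{-n}}$ for $j>M_n$. Since $M_0=0$,
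$$\sum_j\log\big(1+\mathfrak s_j(\mathsf K)^d\big)\le\sum_{n\ge0}M_{n+1}\log\big(1+C2^{-nd}e^{CR2^{-n}}\big).$$
The terms with $2^n\le R$ are $\lesssim(n+1)^d2^{-n}R^d$. The other terms are $\lesssim(n+1)^d2^{-n}$. The sum is therefore $\lesssim R^d$. ∎

## Appendix B. Proofs of Lemmas 5.2 and 5.5

### B.1. Proof of Lemma 5.2

Let $B=B_b$ and $x=\sigma b$. The operator $S(i\sigma)-I$ is scalar on the spherical harmonics of degree $l$. With $p=l+d/2-1$, these form a space of dimension
$$\frac{2p^{d-2}}{(d-2)!}+O(p^{d-3}).$$
Separation of variables shows that the modulus of the eigenvalue is
$$\pi\,\frac{I_p(x)}{K_p(x)}\quad\text{(Dirichlet)},\qquad\pi\left|\frac{(x^{1-d/2}I_p(x))'}{(x^{1-d/2}K_p(x))'}\right|\quad\text{(Neumann)}.$$
Put $\psi(\tau)=\sqrt{1+\tau^2}-\tau\operatorname{arsinh}\tau$. Both quantities are $\cong e^{2x\psi(p/x)}$, uniformly in $l\ge0$ and $x\ge b$. This follows from the uniform expansions of modified Bessel functions for large order [18, Chapter 10], and from the large-argument expansions for bounded order.

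For large $\tau$ we have $2\psi(\tau)\le-\tau$. The eigenvalues with $p\ge C\sigma$ are therefore $\lesssim e^{-p}$. Their sum is at most $\frac12$ if $C$ is large, and only $O(\sigma^{d-1})$ other eigenvalues remain. This proves the first claim.

Since $\psi(0)=1$ and $\psi'(\tau)=-\operatorname{arsinh}\tau\ge-\tau$, we have $2\psi(\tau)\ge2-\tau^2$. Summing over $p\le\sqrt2\,x$ gives
$$\sum_{\pm,\,j}\log^+\mu_j^\pm\ge\gamma_dx^d-Cx^{d-1},\qquad\gamma_d=\frac2{(d-2)!}\int_0^{\sqrt2}\tau^{d-2}(2-\tau^2)\,d\tau=\frac{2^{(d+5)/2}\,d}{(d+1)!}.$$
Finally, $a_d|B_1|=4/(d!!)^2$, so that
$$\frac{\gamma_d}{a_d|B_1|}=2^{(d+1)/2}\,d\,\frac{d!!}{(d+1)!!}\ge2^{(d+1)/2}\frac d{d+1}\ge2^{d/2}.\qquad∎$$

### B.2. Proof of Lemma 5.5

We use a smoothed form of Carleman's formula. Let $h=\log|s|$ on the upper half-plane. By Theorem 3.2, $\Delta h=2\pi\sum_\zeta\delta_\zeta$, where $\zeta$ runs over the conjugates of the resonances. On the real axis, $h=0$ and $\partial h/\partial(\operatorname{Im}\lambda)=\Theta'$.

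Jensen's formula in a half-disc [24, Lemma 2] reads
$$\int_0^\pi h(Re^{i\theta})\,d\theta=\int_0^R\frac{2\pi n_O(\tau)+2\Theta(\tau)}\tau\,d\tau .$$
The right side is bounded below, because $\Theta$ is eventually positive. Together with the upper bound in Theorem 3.2, this gives
$$\int_0^\pi|h(Re^{i\theta})|\,d\theta\lesssim R^d\qquad(R\ge1).\tag{B.1}$$

Let $1\le R_1\le R_2/8$. Choose $\chi\in C_c^\infty((R_1,R_2);[0,1])$, equal to $1$ on $[2R_1,R_2/2]$, with $|\chi^{(k)}(\varrho)|\lesssim\varrho^{-k}$ for $k=1,2$. Define
$$\varphi(i\varrho e^{i\vartheta})=\chi(\varrho)\,\varrho^{-d}\sin(d|\vartheta|),\qquad|\vartheta|\le\pi/2 .$$
On the real axis, $\varphi=\epsilon_d\chi\varrho^{-d}$. The Laplacian of $\varphi$ is the sum of two terms. One is the measure $2d\,\chi\varrho^{-d-1}d\varrho$ on the imaginary axis. The other is a function $g$, supported where $\varrho\in[R_1,2R_1]\cup[R_2/2,R_2]$, with $|g|\lesssim\varrho^{-d-2}$.

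The logarithmic singularities of $h$ are integrable along lines, so Green's formula gives
$$2\pi\sum_\zeta\varphi(\zeta)=2d\int_0^\infty\chi\,\frac{h(i\varrho)}{\varrho^{d+1}}\,d\varrho+\iint hg-2\epsilon_d\int_0^\infty\chi\,\frac{\Theta'(\varrho)}{\varrho^d}\,d\varrho .$$
We estimate the three terms on the right.

- By hypothesis, the first is at least $2d\gamma\log(R_2/R_1)-C$.
- By (B.1), the second is $O(1)$.
- By integration by parts and Theorem 3.2, the last integral equals $(d\,a_d|O|+o(1))\log(R_2/R_1)+O(1)$, where $o(1)\to0$ as $R_1\to\infty$.

Moreover, $\varphi(\zeta)\le|\zeta|^{-d}$, and $\varphi(\zeta)\le0$ unless $\bar\zeta\in\Sigma$. Hence, for each $\kappa'\in(0,\kappa)$, there are $R_0$ and $C$ such that the resonances $\lambda_j$ satisfy
$$\sum_{\lambda_j\in\Sigma,\ R_1<|\lambda_j|<R_2}|\lambda_j|^{-d}\ \ge\ d\kappa'\log\frac{R_2}{R_1}-C\qquad(R_0\le R_1\le R_2/8).\tag{B.2}$$

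Choose $A\ge8$ with $d\kappa'\log A\ge C+1$. Taking $R_2=R$ and $R_1=R/A$ in (B.2) gives $n_O^\Sigma(R)\ge(R/A)^d$ for $R\ge AR_0$. This is the first claim.

Suppose now that $\limsup R^{-d}n_O^\Sigma(R)<\kappa''<\kappa'$. By partial summation, the left side of (B.2) with $R_1=R_0$ is at most $d\kappa''\log R_2+O(1)$. This contradicts (B.2) as $R_2\to\infty$, and the second claim follows. ∎
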